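\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Opt}{\mathcal{O}}
\newcommand{\PB}{\Phi_{\mathrm{B}}}
\newcommand{\PS}{\Phi^{\star}}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\tr}{tr}

\title{Bethe or NP-Hard: A Dichotomy for the Log-Partition Function\\ on Graphs of Large Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the log-partition function of a pairwise graphical model can be approximated arbitrarily well on graphs of large girth. Fix any finite alphabet, any finite family of real-valued potentials and any degree bound, and allow some variables to be observed. We prove a dichotomy. If passing to a graph cover never increases the Bethe approximation per variable, then on every graph with $N$ variables and girth $g$ its error is $O(N/(\log g)^{1/3})$, and a linear program computes it. If a single model violates this condition, then there is $\epsilon_0>0$ such that, for every $g$, approximation within $\epsilon_0N$ on graphs of girth at least $g$ is NP-hard under randomized reductions. Thus, unless $\mathrm{NP}=\mathrm{RP}$, the Bethe approximation is asymptotically exact at large girth whenever any efficient method is. The proof assumes no correlation decay, monotonicity, symmetry or non-degeneracy.
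\end{abstract}

\noindent{\bf Keywords:} variational inference, log-partition function, Bethe approximation, graph covers, large girth, complexity dichotomy

\section{Introduction}

\noindent{\bf The Setup.}
A \emph{system} consists of an alphabet $\X$ of size $q\ge2$, a degree bound $d\ge3$, and finite non-empty sets of vertex potentials $\X\to[0,B]$ and edge potentials $\X^2\to[0,B]$. Non-negativity is only a normalization. A \emph{model} of the system is a simple graph of maximum degree at most $d$, with one of these potentials on each vertex and on each edge (in either orientation). Any set of vertices may be \emph{observed}, that is, fixed to given values.

Let $G=(V,E)$ be the graph on the $N$ unobserved vertices. We absorb each edge to an observed vertex into the potential of its other end, and we write $G$ for the model as well. Its log-partition function is
\[
\Phi(G)=\log Z(G)=\log\sum_{x\in\X^V}w(x),\qquad w(x)=\exp\Big(\sum_{v\in V}\phi_v(x_v)+\sum_{e\in E}\phi_e(x_e)\Big).
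\]
Since $N\log q\le\Phi(G)\le O(N)$, an additive error $\epsilon N$ is the same as an approximation ratio $1+\Theta(\epsilon)$.

A \emph{pseudomarginal} $b$ is a family of distributions $b_v$ on $\X$ and $b_{uv}$ on $\X^2$, called beliefs, such that $b_{uv}$ has marginals $b_u$ and $b_v$. With $H$ the entropy and $I$ the mutual information, the Bethe approximation is
\[
\PB(G)=\max_bF(b),\qquad F(b)=\sum_v\big(\langle\phi_v,b_v\rangle+H(b_v)\big)+\sum_e\big(\langle\phi_e,b_e\rangle-I(b_e)\big).
\]
It is exact on trees, and graphs without short cycles are its intended domain. We ask for which systems it is accurate on all such graphs, and whether another efficient method can succeed where it fails.

\medskip\noindent{\bf Prior Work.}
Cosson and Shah \cite{CS} set out to bound the approximation ratio of variational methods in terms of the graph. Their variant of the tree-reweighted method has ratio $1+O(1/\beta)$ at girth $\beta\log N$, uniformly over non-negative potentials. Such a guarantee needs a girth that grows with $N$, and it does not distinguish easy potentials from hard ones.

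At large constant girth, the Bethe approximation has been verified under correlation decay and for particular ferromagnets \cite{DM,DMS}, and for homogeneous two-spin systems on regular bipartite graphs \cite{SS}. Recent work treats random cluster models \cite{RC} and Ising models under a spectral condition \cite{MR}. Bapst and Coja-Oghlan \cite{BC} give sufficient conditions for random graphs. Vontobel \cite{Vo} characterized $\PB$ through graph covers, and Ruozzi \cite{Ru} used this to prove $\PB\le\Phi$ for attractive binary models.

For antiferromagnetic two-spin systems, the computational threshold is the uniqueness threshold on trees \cite{We,Sl,SS,LLY}. Much less is known for larger alphabets. Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV} prove hardness for antiferromagnetic systems whose dominant phases on random regular bipartite graphs are unbalanced, non-degenerate and related by symmetries. Hardness for colorings and antiferromagnetic Potts models on bipartite graphs was proved recently \cite{Bip}. These are sufficient conditions on either side, and they do not classify general systems. For optimization with unbounded degrees there is a full classification, due to Thapper and \v{Z}ivn\'y \cite{TZ}: a finite-valued constraint language is either solved by its basic linear relaxation or NP-hard.

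\medskip\noindent{\bf Summary of Contributions.}
An \emph{$L$-cover} $G'$ of $G$ replaces each vertex by $L$ copies, and each edge by a perfect matching between the copies of its ends. Potentials are inherited. Pseudomarginals lift to covers, so $\PB(G')\ge L\,\PB(G)$. Call a system \emph{cover-invariant} if equality holds for all its models and all their covers. We show that this property decides both questions.

\begin{theorem}\label{thm:main}
Fix any system.
\begin{enumerate}
\item[(i)] Suppose that it is cover-invariant. Then every model of girth at least $g\ge3$ satisfies
\[
|\Phi(G)-\PB(G)|\le\frac{CN}{(\log g)^{1/3}},\qquad C=C(q,d,B),
\]
and $\PB(G)$ can be computed within $\epsilon N$ in deterministic time polynomial in $N$ and $1/\epsilon$.
\item[(ii)] Suppose that it is not cover-invariant. Then there is $\epsilon_0>0$ such that, for every $g$, no randomized polynomial-time algorithm approximates $\Phi$ within $\epsilon_0N$ on all models of girth at least $g$, unless $\mathrm{NP}=\mathrm{RP}$.
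\end{enumerate}
\end{theorem}

In particular, if the Bethe approximation has error $\Omega(N)$ along even one sequence of models of diverging girth, then the system is NP-hard to approximate. Part (i) covers, for example, every system whose models have a concave Bethe functional or a unique belief propagation fixed point. It equally applies when several phases coexist. For part (ii), one finite model and one finite cover certify hardness, and the dominant phases need not be identified.

\medskip\noindent{\bf Outline of Paper.}
Section \ref{sec:pre} recalls belief propagation and covers. Section \ref{sec:alg} proves part (i) by conditioning on variables. Section \ref{sec:two} proves a second-moment statement that holds for every model. Section \ref{sec:hard} uses it to prove part (ii), by a reduction from linear equations modulo 2. Section \ref{sec:conc} lists what remains open. The lemmas are proved in the appendices.

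\section{Preliminaries and Background}\label{sec:pre}

We write $G^y$ for $G$ with further vertices observed to have values $y$. In this notation we keep the potentials that have become constant, so that $Z(G)=\sum_yZ(G^y)$. The pseudomarginals of $G^y$ are those of $G$ with the corresponding point masses. We write $d_v$ for the degree of $v$, and $\partial U$ for the set of outside neighbors of $U$.

\subsection{Belief Propagation}

Suppose that $F(b)$ cannot be increased by changing one vertex belief together with the incident edge beliefs. Then $b$ is a \emph{BP fixed point} \cite{YFW}: there are positive messages with
\begin{equation}\label{eq:bp}
\begin{gathered}
m_{uv}\propto e^{\phi_u}\prod_{w\in\partial u\setminus v}h_{wu},\qquad h_{uv}(c)=\sum_am_{uv}(a)e^{\phi_{uv}(a,c)},\\
b_{uv}(a,c)\propto m_{uv}(a)e^{\phi_{uv}(a,c)}m_{vu}(c).
\end{gathered}
\end{equation}
Hence there is $\alpha=\alpha(q,d,B)\in(0,1)$ such that $b_v\ge\alpha$ and $b_{uv}\ge\alpha\,b_u\otimes b_v$ entrywise. Substituting \eqref{eq:bp} in $F$ gives, for every pseudomarginal $b'$,
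\begin{equation}\label{eq:rep}
F(b)-F(b')=\sum_v\KL_v+\sum_{uv\in E}(\KL_{uv}-\KL_u-\KL_v),\qquad \KL_\bullet=\KL(b'_\bullet\,\|\,b_\bullet).
\end{equation}
Let $(K_{uv}f)(c)=\E_{b_{uv}}[f(X_u)\mid X_v=c]$, and let $\mathcal H_v$ be the space of mean-zero functions in $L^2(b_v)$. The operator $K_{uv}:\mathcal H_u\to\mathcal H_v$ has adjoint $K_{vu}$ and norm at most $\theta:=1-\alpha$.

\subsection{Random Covers}

A configuration $x$ on an $n$-cover of $G$ has an empirical pseudomarginal $\hat b(x)$ on $G$, obtained by averaging over the copies of each vertex and edge. Choose the matchings independently and uniformly. A multinomial count \cite{Vo} gives, for every $b$ with entries in $\frac1n\mathbb Z$,
\begin{equation}\label{eq:count}
\E\sum_{x:\,\hat b(x)=b}w(x)=\exp\big(nF(b)+O(N\log n)\big).
\end{equation}
There are $e^{O(N\log n)}$ such $b$. So some $n$-cover $G'$ has $\Phi(G')\le n\PB(G)+O(N\log n)$.

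\subsection{Mixed Pseudomarginals}

A \emph{mixed pseudomarginal} $\pi$ gives a law $\pi_v$ for each $b_v$ and a law $\pi_e$ for each $b_e$, such that the marginal at $v$ of $b_e\sim\pi_e$ has law $\pi_v$. Define $F(\pi)$ by taking the expectation of each term of $F$. Mixed pseudomarginals form a weakly compact set on which $F$ is continuous. Put
\[
\PS(G)=\max_\pi F(\pi),
\]
and call the maximizers \emph{optimal}. A pseudomarginal $b$ on an $L$-cover has an empirical \emph{law} $\pi$, obtained by picking a uniform copy of each vertex and edge, and $F(\pi)=F(b)/L$.

Let $G$ be connected, with universal covering tree $\T$. Call a process on $\T$ \emph{invariant} if deck transformations preserve its distribution. Every $\pi$ is the law of an invariant random pseudomarginal on $\T$, namely the tree-indexed Markov chain with edge laws $\pi_e$.

\emph{Every invariant random pseudomarginal with an optimal law is almost surely a BP fixed point.} Otherwise, for some $v\in V$, we could improve the law by re-optimizing simultaneously at all copies of $v$, which are pairwise non-adjacent.

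\section{Algorithm and Approximation Guarantee}\label{sec:alg}

In this section and its appendices, $C$ denotes constants that depend only on $q,d,B$. Since $|\Phi-\PB|\le CN$ always holds, we assume that $g$ exceeds a large constant.

\medskip\noindent{\bf The Linear Program.}
The algorithm restricts vertex beliefs to a grid and maximizes $F(\pi)$, which is linear in $\pi$. The following lemma is proved in Appendix \ref{app:lp}.

\begin{lemma}\label{lem:lp}
For every model, $\PS(G)$ is the supremum of $\PB(G')/L$ over all $L$ and all $L$-covers $G'$. Every optimal $\pi$ is a weak limit of laws of pseudomarginals on covers. A linear program of size polynomial in $N$ and $1/\epsilon$ computes $\PS(G)$ within $\epsilon N$.
\end{lemma}

So cover invariance says that $\PB=\PS$ on all models, and the algorithmic claim in Theorem \ref{thm:main}(i) follows. It remains to compare $\PB$ with $\Phi$.

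\medskip\noindent{\bf The Lower Bound.}
For a walk $p=(v_0,\dots,v_R)$, let $K_p=K_{v_{R-1}v_R}\cdots K_{v_0v_1}$. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The next lemma shows that optimality over covers forces weak correlation across some cut. Its proof is in Appendix \ref{app:cut}.

\begin{lemma}\label{lem:cut}
Let $G$ have girth at least $g$, and let $b$ be a pseudomarginal with $F(b)=\PS(G)$. There are a vertex $o$ and a connected set $U\ni o$ such that $U\cup\partial U$ induces a tree and
\[
\sum_{w\in\partial U}\|K_{p(w)}\|_2^2\le C/\log g,
\]
where $p(w)$ is the path from $o$ to $w$ in this tree.
\end{lemma}

We now clamp the vertex $o$. Weller and Jebara \cite{WJ} used induction by clamping for attractive binary models.

Fix $a\in\X$. Take the Markov chain on $U$ with edge marginals $b$, condition it on $X_o=a$, and let $b'$ be its marginals. Keep $b'=b$ outside $U$. For an edge $uw$ with $u\in U$ and $w\in\partial U$, set
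\[
\delta_w=K_{p(w)}\big(\mathbf 1_a/b_o(a)-1\big),\qquad b'_{uw}(x,c)=b'_u(x)\big(b_{uw}(c\mid x)-b_w(c)\delta_w(c)\big).
\]
Lemma \ref{lem:cut} gives $\sum_w|\delta_w|^2\le C/\log g$. Since $b_{uw}(c\mid x)\ge\alpha b_w(c)$, the belief $b'_{uw}$ is non-negative. Its marginals are $b'_u$ and $b_w$.

In \eqref{eq:rep}, the terms inside $U$ sum to $-\log b_o(a)$. Each boundary edge contributes $\KL_{uw}-\KL_u\le|\delta_w|^2/\alpha$, because $\KL\le\chi^2$. All other terms vanish. Therefore $\PB(G^{x_o=a})\ge F(b)+\log b_o(a)-C/\log g$, and
\[
\log\sum_ae^{\PB(G^{x_o=a})}\ge\PB(G)-C/\log g.
\]
In a cover-invariant system this applies to every model of girth at least $g$. Induction on $N$ gives
\begin{equation}\label{eq:lower}
\Phi(G)\ge\PB(G)-CN/\log g=\PS(G)-CN/\log g.
\end{equation}

\medskip\noindent{\bf The Upper Bound.}
We derive the upper bound from the lower bound, applied to covers with random observations. This gives the next lemma, proved in Appendix \ref{app:ind}.

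\begin{lemma}\label{lem:ind}
In a cover-invariant system, let $G$ have girth at least $g$. Let $A\subseteq V$, and let $Y=(Y_v)_{v\in A}$ have independent coordinates. Then
\[
\E\,\PB(G^Y)\le\PB(G)-H(Y)+CN/\log g.
\]
\end{lemma}

Let $X$ be a sample from the model. We reveal it in blocks that are almost independent, as in the pinning lemma \cite{Mo,RT}. For a partition $A_1,\dots,A_T$ of $V$, put
\[
\Delta_t=\sum_{v\in A_t}H(X_v\mid X_{A_{<t}})-H(X_{A_t}\mid X_{A_{<t}})\ge0.
\]
Assign the vertices to blocks independently and uniformly, and let $s_v(t)=\E\,H(X_v\mid X_{A_{\le t}\setminus v})$. The chain rule gives $H(X_{A_t}\mid X_{A_{<t}})\ge\sum_{v\in A_t}H(X_v\mid X_{A_{\le t}\setminus v})$. Hence
\[
\E\sum_t\Delta_t\le\frac1T\sum_v\sum_t\big(s_v(t-1)-s_v(t)\big)\le\frac{N\log q}T.
\]
Fix a partition that meets this bound, and let $G_t$ be $G$ with $X_{A_{\le t}}$ observed.

Marton's inequality \cite{Ma} says that a law $\mu$ on $\X^m$ can be coupled with a product law $\nu$ at expected Hamming distance at most $\sqrt{m\,\KL(\mu\|\nu)/2}$. Given $X_{A_{<t}}$, use it to couple $X_{A_t}$ with the product of its conditional marginals. Changing one observed value changes $\PB$ by at most $C$. So Lemma \ref{lem:ind} yields
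\[
\E\,\PB(G_t)\le\E\,\PB(G_{t-1})-H(X_{A_t}\mid X_{A_{<t}})+C\sqrt{|A_t|\Delta_t}+CN/\log g.
\]
Sum over $t$, and use $\PB(G_T)=\log w(X)$ and $\Phi(G)=\E\log w(X)+H(X)$. We get
\[
\Phi(G)\le\PB(G)+CN\big(T^{-1/2}+T/\log g\big).
\]
The choice $T=\lceil(\log g)^{2/3}\rceil$, together with \eqref{eq:lower}, proves Theorem \ref{thm:main}(i). \qed

\section{Optimal Pseudomarginals for Two Replicas}\label{sec:two}

The reduction needs lower bounds on $\Phi$ for random covers, and hence a second moment. Let $G^{\otimes2}$ be the model on the same graph with alphabet $\X^2$ and weight $w(x)w(y)$. The following lemma is proved in Appendix \ref{app:two}.

\begin{lemma}\label{lem:two}
For every connected model, $\PS(G^{\otimes2})=2\PS(G)$. Under every optimal mixed pseudomarginal of $G^{\otimes2}$, each edge belief is almost surely the product of its two replica marginals.
\end{lemma}

For random regular bipartite graphs, the analogue of the first sentence is the second-moment theorem of \cite{GSV}, which is proved there with matrix norms. Our proof starts from Bowen's splitting argument \cite{Bo}. Most of the work goes into the equality case.

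Write $\|b-b'\|=\sum_e\|b_e-b'_e\|_1$. By compactness, for every $\tau>0$ there is $\zeta=\zeta(G,\tau)>0$ with the following property. If $\beta$ is a two-replica pseudomarginal on an $L$-cover of $G$, with replica marginals $b$ and $b'$, then
\begin{equation}\label{eq:stab}
\|\beta-b\otimes b'\|\ge\tau L\quad\Longrightarrow\quad F(\beta)\le L\big(2\PS(G)-\zeta\big).
\end{equation}
The constant $\zeta$ does not depend on the cover. This matters because the supremum in Lemma \ref{lem:lp} need not be attained.

\section{Hardness of Approximation}\label{sec:hard}

Suppose that the system is not cover-invariant. Fix a connected model $G$ with $\PB(G)<\PS(G)$. Write $\PS=\PS(G)$, and let $\Opt$ be the compact set of its optimal mixed pseudomarginals.

As in \cite{Sl,SS,GSV}, we join large random graphs by sparse connections. Here the connections are tree gadgets that test the parity of three phases. This lets us bound all competing phases at once, without knowing them.

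\subsection{Gadgets}

A \emph{gadget} with $r$ groups is a model on a forest with $k$ distinguished leaves, called inputs, which carry no vertex potential. Input $j$ is labelled by a directed edge $e_j$ of $G$ and a group $a_j\in[r]$.

Let $\tilde e_1,\dots,\tilde e_k$ be distinct edges of a cover, lying above $e_1,\dots,e_k$. To \emph{insert} the gadget there, delete these edges and identify input $j$ with the tail of $\tilde e_j$. No degree increases. After summing over the inner vertices of the gadget, the weight of a configuration is multiplied by
\[
W(x_{\tilde e_1},\dots,x_{\tilde e_k})=Z_{\rm gadget}(\text{values at the tails})\prod_je^{-\phi_{e_j}(x_{\tilde e_j})}.
\]
For distributions $p_j$ on $\X^2$, put $\Theta(p_1,\dots,p_k)=\log\E_{p_1\otimes\dots\otimes p_k}W$. For mixed pseudomarginals $\pi^1,\dots,\pi^r$, put $\bar\Theta(\pi^1,\dots,\pi^r)=\E\,\Theta(p_1,\dots,p_k)$, where the $p_j\sim\pi^{a_j}_{e_j}$ are independent. Both functions are continuous.

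The next lemma, proved in Appendix \ref{app:gadget}, is where we use $\PB(G)<\PS$.

\begin{lemma}\label{lem:gadget}
There is a gadget with the following property. For every $(\pi^1,\dots,\pi^r)\in\Opt^r$, there are continuous functions $f_j$ with $|f_j|\le\frac13$ such that
\[
\E\Big[\Theta(p_1,\dots,p_k)\prod_jf_j(p_j)\Big]>0,
\]
and $\E f_j(p_j)=0$ for three inputs that lie in three distinct groups.
\end{lemma}

\subsection{Random Covers with Sparse Gadgets}

Fix this gadget. Let $G'$ be an $L$-cover of $G$. Let $\lambda$ be a distribution on $k$-tuples of directed edges of $G'$ above $(e_1,\dots,e_k)$, in which each coordinate takes each value with probability at most $r/L$. Given $\eta\in(0,1)$ and $g$, build a model $\widehat G$ as follows.
\begin{enumerate}
\item Take a random $n$-cover of $G'$, with $n=L^{k+2}$.
\item Draw $\lfloor\eta nL\rfloor$ independent tuples from $\lambda$. Lift each edge of each tuple independently and uniformly.
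\item Insert the gadget at each tuple whose edges were all drawn only once.
\item Delete every edge that lies on a cycle of length less than $g$, counting parallel edges as cycles.
\end{enumerate}
The result is a model of the system, of girth at least $g$. For a pseudomarginal $b$ on $G'$, define
\[
\Psi(b)=F(b)/L+\eta\,\E_\lambda\Theta(b_{\tilde e_1},\dots,b_{\tilde e_k}).
\]

\begin{lemma}\label{lem:sparse}
For every $\epsilon>0$ and every sufficiently small $\eta>0$, there is $\delta>0$ such that the following holds for every fixed $g$. With probability $1-o(1)$ as $L\to\infty$, uniformly in $G'$ and $\lambda$,
\[
\sup_{b:\,F(b)\ge L(\PS-\delta)}\Psi(b)-\epsilon\eta\ \le\ \frac{\Phi(\widehat G)}{nL}\ \le\ \max_b\Psi(b)+\epsilon\eta.
\]
\end{lemma}

The proof is in Appendix \ref{app:sparse}.

\subsection{The Reduction}

\noindent{\em The source problem.}
H{\aa}stad \cite{Ha} considers systems of equations $\sigma_i\sigma_j\sigma_l=s$ over $\{\pm1\}$, each in three distinct variables. For every $\varsigma>0$, it is NP-hard to distinguish YES instances, where some assignment satisfies a $1-\varsigma$ fraction of the equations, from NO instances, where none satisfies more than a $\frac12+\varsigma$ fraction.

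Make one clone of each variable for each of its occurrences, and index the clones by $[m]$. Sample $(i_1,i_2,i_3,s)$ by choosing a random equation, ordering its variables at random, and replacing each by a random clone of itself. Each $i_a$ is uniform on $[m]$. In a YES instance, some $\sigma\in\{\pm1\}^m$ has $\E[s\sigma_{i_1}\sigma_{i_2}\sigma_{i_3}]\ge1-2\varsigma$. In a NO instance,
\begin{equation}\label{eq:no}
\big|\E[s\,y^1_{i_1}y^2_{i_2}y^3_{i_3}]\big|\le9\varsigma\qquad\text{for all }y^1,y^2,y^3\in[-1,1]^m.
\end{equation}
To see this, first average over clones. For $y^1=y^2=y^3$ the form is multilinear and odd, so its absolute value is at most $2\varsigma$. Polarization loses a factor $27/6$.

\medskip\noindent{\em Constants.}
We make the following choices in order. None depends on the instance or on $g$.
\begin{enumerate}
\item Let $(\pi^1,\dots,\pi^r)$ maximize $\bar\Theta$ on $\Opt^r$, with value $\Theta^\star$. Apply Lemma \ref{lem:gadget} to it, and call the positive expectation $\gamma$. Number the three centered inputs, and their groups, $1,2,3$. Put $\epsilon=\gamma/10$.
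\item Take $\eta$ small enough for Lemma \ref{lem:sparse}, and so small that all mixed pseudomarginals $\rho^1,\dots,\rho^r$ satisfy
\begin{equation}\label{eq:first}
\frac1r\sum_aF(\rho^a)+\eta\,\bar\Theta(\rho^1,\dots,\rho^r)\le\PS+\eta(\Theta^\star+\epsilon).
\end{equation}
This is possible because the maximizers of the left side accumulate on $\Opt^r$ as $\eta\to0$. Take $\delta\le\epsilon\eta$ as in Lemma \ref{lem:sparse}.
\item By Lemma \ref{lem:lp}, choose covers $G_1,\dots,G_r$ of a common degree $\ell$, with pseudomarginals whose laws $\tilde\pi^a$ are close to $\pi^a$. Let $\bar f_j$ be the mean of $f_j$ under $\tilde\pi^{a_j}_{e_j}$. We require $F(\tilde\pi^a)\ge\PS-\delta$, $\bar\Theta(\tilde\pi^1,\dots,\tilde\pi^r)\ge\Theta^\star-\epsilon$, and
\[
\tilde\gamma:=\E_{\tilde\pi}\Big[\Theta\prod_{j\le3}(f_j-\bar f_j)\prod_{j>3}f_j\Big]\ge9\epsilon.
\]
\item Approximate $\Theta$ uniformly within $\epsilon$ by a polynomial in the entries of $p_1,\dots,p_k$. Let $C_0$ be the sum of the absolute values of its coefficients. Take $\varsigma\le1/20$ with $9C_0\varsigma\le\epsilon$.
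\end{enumerate}

\medskip\noindent{\em The construction.}
Let $Q_a$ be the $\ell^2$-cover of $G$ whose vertices and edges are the pairs of vertices and edges of $G_a$ above the same element of $G$. The two projections lift the pseudomarginal of $G_a$ to pseudomarginals $b^+$ and $b^-$ on $Q_a$. At a uniform edge above $e$, they are independent with law $\tilde\pi^a_e$. They will encode the two truth values.

For an edge $\tilde e$ of $Q_{a_j}$ above $e_j$, put
\[
\xi_j(\tilde e)=\begin{cases}f_j(b^+_{\tilde e})-f_j(b^-_{\tilde e}),&j\le3,\\ f_j(b^+_{\tilde e})+f_j(b^-_{\tilde e})-\bar f_j,&j>3.\end{cases}
\]
Then $|\xi_j|\le1$. The conditional mean of $\xi_j$ given $b^\pm_{\tilde e}$ is $\pm(f_j(b^\pm_{\tilde e})-\bar f_j)$ for $j\le3$, and $f_j(b^\pm_{\tilde e})$ for $j>3$.

Let $G'$ be the disjoint union of copies $Q_{a,i}$ of $Q_a$, for $a\in[r]$ and $i\in[m]$. Thus $L=rm\ell^2$. Sample $(i_1,i_2,i_3,s)$ as above, and sample $i_4,\dots,i_r$ independently and uniformly. Then choose each $\tilde e_j$ independently and uniformly above $e_j$ in $Q_{a_j,i_{a_j}}$. Call this law $\lambda_0$.

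Let $\lambda$ be the law of the tuple after reweighting $\lambda_0$ by $1+s\prod_j\xi_j(\tilde e_j)$. Since $\xi_1,\xi_2,\xi_3$ have mean zero, $\lambda$ is a probability distribution and each $\tilde e_j$ is still uniform on $L/r$ edges. The reduction outputs $\widehat G$, which has polynomial size. For every $b$,
\begin{equation}\label{eq:split}
\Psi(b)=\Big(\frac{F(b)}L+\eta\,\E_{\lambda_0}\Theta\Big)+\eta\,\E_{\lambda_0}\Big[s\,\Theta\prod_j\xi_j\Big].
\end{equation}

\medskip\noindent{\em YES instances.}
Use $b^{\sigma_i}$ on $Q_{a,i}$. Then $F(b)\ge L(\PS-\delta)$, and the first term of \eqref{eq:split} is at least $\PS+\eta(\Theta^\star-2\epsilon)$. The second term equals $\eta\tilde\gamma\,\E[s\sigma_{i_1}\sigma_{i_2}\sigma_{i_3}]\ge8\epsilon\eta$. By Lemma \ref{lem:sparse}, with high probability,
\[
\Phi(\widehat G)/nL\ge\PS+\eta(\Theta^\star+5\epsilon).
\]

\medskip\noindent{\em NO instances.}
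Let $b$ be arbitrary, and let $\rho^{a,i}$ be its law on $Q_{a,i}$. The first term of \eqref{eq:split} is the average of the left side of \eqref{eq:first} at $(\rho^{1,i_1},\dots,\rho^{r,i_r})$.

In the second term, replace $\Theta$ by the polynomial, at a cost of at most $\epsilon\eta$. Given $i_1,\dots,i_r$, the edges are independent. So each monomial contributes $\E[s\prod_ay^a_{i_a}]$ for some vectors $y^a\in[-1,1]^m$, and \eqref{eq:no} bounds this by $9\varsigma$. The second term is therefore at most $2\epsilon\eta$. By Lemma \ref{lem:sparse}, with high probability,
\[
\Phi(\widehat G)/nL\le\PS+\eta(\Theta^\star+4\epsilon).
\]

The model $\widehat G$ has at most $C_1nL$ variables, where $C_1$ is the total size of $G$ and the gadget. An estimate within $\epsilon_0N$, with $\epsilon_0=\epsilon\eta/(3C_1)$, separates the two cases. This would give $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$. Theorem \ref{thm:main}(ii) follows. \qed

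\section{Conclusions}\label{sec:conc}

For pairwise systems of bounded degree, invariance of the Bethe approximation under covers decides whether the log-partition function can be approximated arbitrarily well at large girth. When it can, the Bethe approximation achieves this.

Several questions remain. We do not treat hard constraints. Part (i) uses cover invariance for models with observed variables, whereas the reduction needs observed variables only if the violating model has them. We give no procedure for deciding cover invariance, and we do not claim that the rate $(\log g)^{-1/3}$ is sharp. The main open question is whether a similar dichotomy holds on all graphs of bounded degree, with region-based approximations in place of Bethe's.

\appendix

\section{Proof of Lemma \ref{lem:lp}}\label{app:lp}

Let $\chi_e(p,p')\in[0,B]$ be the maximum of $\langle\phi_e,b_e\rangle-I(b_e)$ over couplings $b_e$ of $p$ and $p'$. After optimizing the edge beliefs, $F$ becomes
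\begin{equation}\label{eq:chi}
\sum_v\big(\langle\phi_v,b_v\rangle+H(b_v)\big)+\sum_{uv\in E}\chi_{uv}(b_u,b_v).
\end{equation}
The function $\chi_e$ is $B$-Lipschitz in each argument for total variation. Indeed, we can turn $p$ into $\tilde p$ by a channel that changes its input with probability $d_{\rm TV}(p,\tilde p)$, and this does not increase $I$. The maximizing coupling is unique by strict concavity, so it is continuous in $(p,p')$.

Let $D_k$ be the set of distributions on $\X$ with entries in $\frac1k\mathbb Z$. Rounding the vertex beliefs to $D_k$ changes \eqref{eq:chi} by $O(N\log k/k)$. A \emph{grid solution} consists of consistent distributions on $D_k$ at the vertices and on $D_k^2$ at the edges. Its value, the expectation of \eqref{eq:chi}, is linear in $O(Nk^{2q})$ variables. By rounding, the best value lies between $\PS-O(N\log k/k)$ and $\PS$. This is the linear program.

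Rational grid solutions are dense among all grid solutions. One with common denominator $L$ is the law of a pseudomarginal on an $L$-cover: label the copies of each vertex, and match them, in the prescribed proportions. Under an optimal $\pi$, the edge beliefs are almost surely the maximizing couplings. Rounding $\pi$ and letting $k\to\infty$ now proves the first two claims. \qed

\section{Proof of Lemma \ref{lem:cut}}\label{app:cut}

If $G$ has an isolated vertex $o$, take $U=\{o\}$. So assume that it has none.

\medskip\noindent{\em Step 1: a certificate on the edges.}
The scalar analogue of this step appears in the study of Gaussian message passing \cite{RuT}. For $e=uv$, define on $\mathcal H_u\oplus\mathcal H_v$
\[
\mathsf C_e=\begin{pmatrix}I&K_{vu}\\K_{uv}&I\end{pmatrix}\succ0.
\]
Given $\delta_e=(\delta_u,\delta_v)$, let $(f_u,f_v)=\mathsf C_e^{-1}\delta_e$. The belief $b_e(1+tf_u+tf_v)$ has marginals $b_u(1+t\delta_u)$ and $b_v(1+t\delta_v)$. Its divergence from $b_e$ is $\frac{t^2}2\langle\delta_e,\mathsf C_e^{-1}\delta_e\rangle+O(t^3)$.

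Let $S_e\succeq0$ be matrices whose diagonal blocks $S_u,S_v$ depend only on the vertex. Take $\delta_e$ Gaussian with covariance $S_e$, and truncate $\delta_u$ and $\delta_v$ by the same rule on all edges. For small $t$ this defines a mixed pseudomarginal, whose value is at most $F(b)$. Apply \eqref{eq:rep}, let $t\to0$, and remove the truncation. We obtain
\[
\sum_e\tr(\mathsf C_e^{-1}S_e)-\sum_v(d_v-1)\tr S_v\ge0.
\]
This semidefinite program is strictly feasible. By duality, there are symmetric operators $\Lambda_{e,v}$ with $\sum_{e\ni v}\Lambda_{e,v}=(d_v-1)I$ and $\mathsf C_e^{-1}\succeq\Lambda_{e,u}\oplus\Lambda_{e,v}$. Put $P_{e,v}=I-\Lambda_{e,v}$, so that $\sum_{e\ni v}P_{e,v}=I$.

Write $K=K_{uv}$. At the vector $(f,Kf+y)$, the quadratic form of $\mathsf C_e^{-1}$ equals $|f|^2+\langle y,(I-KK^*)^{-1}y\rangle$. Hence, for all $f$ and $y$,
\begin{equation}\label{eq:cert}
\langle f,P_{e,u}f\rangle+\frac{|y|^2}{1-\theta^2}\ge\langle Kf+y,\Lambda_{e,v}(Kf+y)\rangle.
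\end{equation}

\medskip\noindent{\em Step 2: the certificate is positive.}
Write $P_+$ and $P_-$ for positive and negative parts. Taking $y=0$ in \eqref{eq:cert} gives $\tr(P_{e,u})_-\le\theta^2\tr(P_{e,v}-I)_+$.

Rotfel'd's inequality \cite{Ro} states that $\sum_i\tr f(A_i)\le\tr f(\sum_iA_i)$ when $A_i\succeq0$ and $f$ is convex with $f(0)=0$. Apply it to $f(x)=(x-1)_+$ and the operators $(P_{e,v})_+$, whose sum is $I+\sum_e(P_{e,v})_-$. It gives
\[
\sum_{e\ni v}\tr(P_{e,v}-I)_+\le\sum_{e\ni v}\tr(P_{e,v})_-.
\]
So $\sum_{v,e}\tr(P_{e,v})_-$ is at most $\theta^2$ times itself, and vanishes. Therefore $0\preceq P_{e,v}\preceq I$ and $0\preceq\Lambda_{e,v}\preceq I$.

\medskip\noindent{\em Step 3: good walks.}
All walks below are non-backtracking. If $p$ ends at $v$ through the edge $e$, let $\Lambda_p=\Lambda_{e,v}=\sum_{e'\ne e}P_{e',v}$. For a walk of length zero, let $\Lambda_p=I$. Taking $y=(1-\theta^2)\Lambda_{e,v}Kf$ in \eqref{eq:cert} gives
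\[
\langle f,P_{e,u}f\rangle\ge\langle Kf,\Lambda_{e,v}Kf\rangle+(1-\theta^2)|\Lambda_{e,v}Kf|^2.
\]
Summing over the one-step extensions $p'$ of $p$, we get
\[
\tr(K_p^*\Lambda_pK_p)\ge\sum_{p'}\Big(\tr(K_{p'}^*\Lambda_{p'}K_{p'})+(1-\theta^2)\|\Lambda_{p'}K_{p'}\|_2^2\Big).
\]
The traces are non-negative, so the inequality telescopes. Over all walks of positive length from any one vertex, $\sum_p\|\Lambda_pK_p\|_2^2\le q/(1-\theta^2)$.

Choose $\tau>0$ with $\theta(1+\tau\sqrt{dq})\le\sqrt\theta$. Call a walk of positive length \emph{good} if $\|\Lambda_pK_p\|_2\ge\tau\|K_p\|_2$, and \emph{bad} otherwise. For every $o$,
\begin{equation}\label{eq:good}
\sum_{p\text{ good, from }o}\|K_p\|_2^2\le C.
\end{equation}

\medskip\noindent{\em Step 4: runs of bad walks.}
Fix $r$. For $R\ge r$, let $\Sigma_v^R=\sum_pK_pK_p^*$. The sum is over walks of length $R$ that start anywhere, end at $v$, and have only bad prefixes among those of length in $(r,R]$. Let $t_R=\max_v\|\Sigma^R_v\|_{\rm op}$, so that $t_r\le d^r$.

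Split $\Sigma_v^{R+1}=\sum_{e\ni v}\Sigma_e$ according to the last edge. Then $\|\Sigma_e\|_{\rm op}\le\theta^2t_R$. Since the walks are bad, $\tr(\Lambda_{e,v}\Sigma_e\Lambda_{e,v})\le\tau^2\tr\Sigma_e\le\tau^2q\theta^2t_R$. For a unit vector $z$, Step 2 gives $\sum_e|P_{e,v}z|^2\le1$. Writing $z=P_{e,v}z+\Lambda_{e,v}z$, we find
\[
\Big(\sum_e|\Sigma_e^{1/2}z|^2\Big)^{1/2}\le\theta\sqrt{t_R}\,\big(1+\tau\sqrt{dq}\big)\le\sqrt{\theta t_R}.
\]
So $t_{R+1}\le\theta t_R$. Fix an integer $\rho$ with $d\theta^{\rho-1}\le\frac12$. Then $t_{\rho r}\le2^{-r}$.

\medskip\noindent{\em Step 5: the cut.}
Let $J$ be the largest integer with $2\rho^J+2\le g$, so that $J=\Theta(\log g)$. For $o\in V$ and $0\le j<J$, follow each walk from $o$. Stop at its first good prefix of length greater than $\rho^j$, or at length $\rho^{j+1}$ if that comes first. The stopping points form $\partial U$, where $U$ is the set of vertices visited before stopping. By the girth bound, $U\cup\partial U$ induces a tree.

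Sum $\sum_{w\in\partial U}\|K_{p(w)}\|_2^2$ over all $o$ and $j$. Each good walk occurs at most once, so by \eqref{eq:good} the good walks contribute at most $CN$. By Step 4, the others contribute at most $\sum_jqN2^{-\rho^j}\le qN$. Some pair $(o,j)$ therefore has sum at most $C/J$. \qed

\section{Proof of Lemma \ref{lem:ind}}\label{app:ind}

Let $G'$ be an $n$-cover with $\Phi(G')\le n\PB(G)+o(n)$. Its girth is at least $g$. Give the copies of the vertices in $A$ independent values $Y'$, with the same marginals as $Y$. The Gibbs variational inequality and \eqref{eq:lower} give
\[
\Phi(G')\ge nH(Y)+\E\,\Phi(G'^{\,Y'})\ge nH(Y)+\E\,\PS(G'^{\,Y'})-CnN/\log g.
\]
We will let $n\to\infty$. So it suffices to prove
\begin{equation}\label{eq:transfer}
\E\,\PS(G'^{\,Y'})\ge n\,\E\,\PB(G^Y)-CnN\sqrt{(\log g)/g}.
\end{equation}

Let $b_v(Y)$ be the vertex beliefs of a Bethe maximizer for $G^Y$, rounded to the grid $D_g$ of Appendix \ref{app:lp}. Let $B_r(v)$ be the ball of radius $r$ around $v$, and let $R=\lfloor g/2\rfloor-2$. For $0\le r<R$, let $\pi_v^r$ be the conditional law of $b_v(Y)$ given $Y$ on $B_r(v)$. Let $\pi^r_{uv}$ be the conditional law of $(b_u(Y),b_v(Y))$ given $Y$ on $B_r(u)\cup B_r(v)$. Evaluated on these laws, \eqref{eq:chi} has expectation at least $\E\,\PB(G^Y)-CN(\log g)/g$.

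These laws are almost consistent. Put $s_v(r)=H(b_v(Y)\mid Y_{B_r(v)})\le\log|D_g|\le C\log g$, where $b_v(Y)$ is viewed as a $D_g$-valued random variable. We have $B_r(u)\cup B_r(v)\subseteq B_{r+1}(v)$. By Pinsker's inequality, the expected total variation distance between $\pi_v^r$ and the $v$-marginal of $\pi^r_{uv}$ is at most $\sqrt{s_v(r)-s_v(r+1)}$. Averaging over $r$, we find an $r$ for which these distances sum to at most $CN\sqrt{(\log g)/R}$.

Each law is a function of $Y$ on a ball of radius at most $R$. The covering map is an isomorphism on such balls, and $Y'$ has the same distribution on them as $Y$. Apply the same functions to $Y'$ on $G'$. Then correct each edge law so that it has the prescribed marginals. This changes it in total variation by at most the sum of its two discrepancies. The result is a grid solution for $G'^{\,Y'}$. Since $0\le\chi_e\le B$, we obtain \eqref{eq:transfer}. \qed

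\section{Proof of Lemma \ref{lem:two}}\label{app:two}

Consider invariant processes on $\T$ that consist of an environment $\omega$ and finite-valued labels. Entropies and the Markov property are always conditional on $\omega$. Choosing any one copy of each vertex and edge of $G$, define
\[
S(X)=\sum_{e\in E}H(X_e)-\sum_{v\in V}(d_v-1)H(X_v),\qquad \En(X)=\sum_v\E\phi_v(X_v)+\sum_e\E\phi_e(X_e).
\]
Define $S(X\mid Y)$ in the same way, conditioning also on the whole process $Y$. The conditional marginals of $X$ form an invariant random pseudomarginal. Hence, for $\X$-valued $X$,
\begin{equation}\label{eq:post}
\En(X)+S(X)\le\PS(G),\qquad\En(X)+S(X\mid Y)\le\PS(G).
\end{equation}

\medskip\noindent{\em Step 1: a chain rule.}
We claim that if $(X,Y)$ is a Markov chain on $\T$, then
\begin{equation}\label{eq:chain}
S(X,Y)\le S(Y)+S(X\mid Y),\quad\text{with equality if and only if $Y$ is Markov.}
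\end{equation}
This is Bowen's splitting argument \cite{Bo}, which we include for completeness. Fix a directed edge $uv$ of $G$. At every copy of $u$, replace $Y_u$ by $(Y_u,Y_v)$. This decreases $S(Y)$ by $\sum_{w\in\partial u\setminus v}I(Y_v;Y_w\mid Y_u)$. The pair $(X,Y)$ stays Markov, and the same calculation shows that $S(X,Y)$ does not change.

Repeat this, cycling through the directed edges. Each label $Y_v$ grows to the whole process. By martingale convergence, $S(X,Y)-S(Y)$ increases to $S(X\mid Y)$. This proves the inequality, with equality if $Y$ is Markov.

Conversely, equality forces every mutual information above to vanish. Each split's edge marginals are then determined by the previous ones, exactly as for the Markov chain with the edge marginals of $Y$. By induction, $Y$ has the law of that chain.

\medskip\noindent{\em Step 2: the value.}
Realize an optimal mixed pseudomarginal of $G^{\otimes2}$ as an invariant random pseudomarginal $\beta$, and take $\omega=\beta$. Let $(X,Y)$ be the Markov chain with edge marginals $\beta$. Beliefs of the form $b\otimes b$ show that $\PS(G^{\otimes2})\ge2\PS(G)$. On the other hand, \eqref{eq:chain} and \eqref{eq:post} give
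\[
\PS(G^{\otimes2})=\En(X)+\En(Y)+S(X,Y)\le\big(\En(Y)+S(Y)\big)+\big(\En(X)+S(X\mid Y)\big)\le2\PS(G).
\]
So equality holds throughout. In particular $Y$ is Markov, and its pseudomarginal $b'$ has an optimal law. By symmetry, so does the pseudomarginal $b$ of $X$. Thus $\beta$, $b$ and $b'$ are almost surely BP fixed points.

\medskip\noindent{\em Step 3: messages that need no normalization.}
Fix $\omega$. Let $\nu,\nu'$ be the Markov chains of $b,b'$, with operators $K,K'$ acting on all functions. Let $M_{uv}>0$ be the message of $\beta$ divided by the product of the messages of $b$ and $b'$. By \eqref{eq:bp},
\begin{equation}\label{eq:M}
M_{uv}\propto\prod_{w\in\partial u\setminus v}(K_{wu}\otimes K'_{wu})M_{wu},\qquad\beta_{uv}\propto(b_{uv}\otimes b'_{uv})M_{uv}M_{vu}.
\end{equation}
The replica marginals of $\beta_{uv}$ are $b_{uv}$ and $b'_{uv}$. So both
\[
\sum_{a,c}b_{uv}(a,c)M_{uv}(a,a')M_{vu}(c,c')\quad\text{and}\quad\sum_{a',c'}b'_{uv}(a',c')M_{uv}(a,a')M_{vu}(c,c')
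\]
are positive constants. The first shows that the constant function is a linear combination of the functions $M_{vu}(c,\cdot)$. Taking this combination in the second shows that $\sum_{a'}b'_u(a')M_{uv}(a,a')$ does not depend on $a$. Scale $M_{uv}$ so that this sum is $1$.

Let $U$ be a finite subtree, and write $M_w$ for the message from $w\in\partial U$ towards $U$. On $U\cup\partial U$, the law of $(X,Y)$ is proportional to $(\nu\otimes\nu')\prod_wM_w(X_w,Y_w)$. Since $Y$ has law $\nu'$, the quantity $\E_\nu\prod_wM_w(X_w,c_w)$ does not depend on the values $c_w$. Averaging $c_w$ over $b'_w$ removes the factor of $w$. Therefore
\begin{equation}\label{eq:one}
\E_\nu\prod_{w\in J}M_w(X_w,c_w)=1\qquad\text{for all $J\subseteq\partial U$ and all }(c_w).
\end{equation}
In particular, both relations in \eqref{eq:M} are equalities.

For a directed edge $uv$ of $\T$, let $\partial_R$ be the set of vertices at distance $R$ from $u$ on the side of $u$. Put
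\[
\ell^R_{uv}(a)=\E_{\bar X\sim\nu}\Big[\prod_{w\in\partial_R}M_w(\bar X_w,Y_w)\Bigm|\bar X_u=a\Big].
\]
By \eqref{eq:M}, this is a martingale in $R$. By \eqref{eq:one}, it lies in $[0,1/\alpha]$. Its limit $\ell_{uv}$ depends only on $Y$ on the side of $u$, and
\[
\E[\ell_{uv}(a)\mid Y_u]=M_{uv}(a,Y_u),\qquad\E\,\ell_{uv}(a)=1.
\]
Given $Y$, the law of $X$ on $U\cup\partial U$ is $\nu\prod_w\ell_w(X_w)$. Passing to the limit in \eqref{eq:one} gives
\begin{equation}\label{eq:onel}
\E_{\bar X\sim\nu}\prod_{w\in J}\ell_w(\bar X_w)=1\qquad(J\subseteq\partial U).
\end{equation}
The values $c_w$ in \eqref{eq:one} were arbitrary. So \eqref{eq:onel} also holds when the $\ell_w$ are replaced by independent copies.

\medskip\noindent{\em Step 4: second moments of the messages.}
Let $X^1,X^2$ be conditionally independent copies of $X$ given $(\omega,Y)$. The branches of $Y$ outside a finite subtree are conditionally independent given the values on that subtree. So the formula for the conditional law of $X$ shows that $(X^1,X^2,Y)$ is Markov. Apply \eqref{eq:chain} in both orders:
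\[
S(Y)+2S(X\mid Y)=S(X^1,X^2,Y)\le S(X^1,X^2)+S(Y\mid X^1,X^2).
\]
Add $2\En(X)+\En(Y)$ to both sides. By Step 2 the left side becomes $3\PS(G)$. By \eqref{eq:post}, it follows that $2\En(X)+S(X^1,X^2)\ge2\PS(G)$. So the pseudomarginal of $(X^1,X^2)$ has an optimal law, and is a BP fixed point of $G^{\otimes2}$.

Fix $\omega$ again. The edge density of this fixed point with respect to $b_{uv}\otimes b_{uv}$ is
\[
\E\big[\ell_{uv}(a_1)\ell_{uv}(a_2)\ell_{vu}(c_1)\ell_{vu}(c_2)\big].
\]
As in \eqref{eq:M}, it is a product of two messages. Average $(c_1,c_2)$ over $b_v\otimes b_v$, and use \eqref{eq:onel}. This identifies the message from $u$, up to a scalar, as $A_{uv}=\E[\ell_{uv}\otimes\ell_{uv}]$. Hence
\[
A_{uv}\propto\prod_{w\in\partial u\setminus v}(K_{wu}\otimes K_{wu})A_{wu}.
\]

\medskip\noindent{\em Step 5: the messages are constant.}
Take \emph{independent} copies $\ell_w$ for $w\in\partial_R$, and put $\ell^\circ(a)=\E_\nu[\prod_w\ell_w(\bar X_w)\mid\bar X_u=a]$. By Step 4, $\E[\ell^\circ\otimes\ell^\circ]$ is proportional to $A_{uv}$. By \eqref{eq:onel}, the two are equal. Expand
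\[
\ell^\circ=1+\sum_{\emptyset\ne J\subseteq\partial_R}\psi_J,\qquad\psi_J(a)=\E_\nu\Big[\prod_{w\in J}(\ell_w(\bar X_w)-1)\Bigm|\bar X_u=a\Big].
\]
By independence, the random variables $\psi_J(a)$ are centered and orthogonal.

The function $\ell^\circ$ is computed from $\partial_R$ by applying $K$ along edges and multiplying at vertices. Repeat this computation with
\[
\tilde K_{yz}f=\frac{K_{yz}f-\alpha\,\E_{b_y}f}{1-\alpha}
\]
in place of $K_{yz}$, and call the result $\tilde\ell$. The operator $\tilde K_{yz}$ preserves non-negativity and constants. On mean-zero functions it equals $K_{yz}/\theta$. By \eqref{eq:onel}, every function that passes along an edge between $J$ and $u$ in the computation of $\psi_J$ has mean zero. Therefore
\[
\tilde\ell=1+\sum_{J\ne\emptyset}\theta^{-e(J)}\psi_J,
\]
where $e(J)\ge R$ is the number of these edges. The function $\tilde\ell$ is non-negative and has mean $1$ under $b_u$, so it is at most $1/\alpha$. By orthogonality,
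\[
\operatorname{Var}\ell_{uv}(a)=\operatorname{Var}\ell^\circ(a)\le\theta^{2R}\operatorname{Var}\tilde\ell(a)\le\theta^{2R}/\alpha^2.
\]
Let $R\to\infty$. Then $\ell_{uv}\equiv1$, so $M_{uv}\equiv1$ and $\beta_{uv}=b_{uv}\otimes b'_{uv}$. \qed

\section{Proof of Lemma \ref{lem:gadget}}\label{app:gadget}

For positive vectors, let $d_{\rm H}(h,h')=\max\log(h/h')-\min\log(h/h')$ be Hilbert's projective distance. Multiplying both vectors entrywise by a positive vector preserves it. A matrix $e^{\phi_e}$ has image of diameter at most $2B$, and by Birkhoff's theorem \cite{Bi} it contracts $d_{\rm H}$ by the factor $\tanh(B/2)<1$.

\medskip\noindent{\em Step 1: some message fluctuates.}
For a belief $p$ on a directed edge $uv$, define
\[
m_p(a)=\sum_cp(a,c)e^{-\phi_{uv}(a,c)},\qquad h_p(c)=\sum_am_p(a)e^{\phi_{uv}(a,c)}.
\]
At a BP fixed point, these are the messages up to scalars. Suppose that under some $\pi\in\Opt$ every $h_p$ were deterministic up to a scalar. Then every vertex belief would be deterministic, and $\PB(G)=\PS$, which is false. By compactness of $\Opt$, there is $c_0>0$ such that every $\pi\in\Opt$ has a directed edge $e$ with $\E\,d_{\rm H}(h_p,h_{p'})\ge c_0$ for independent $p,p'\sim\pi_e$. Fix $R\ge1$ with $4qB\tanh(B/2)^R<c_0$.

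\medskip\noindent{\em Step 2: mirrored trees.}
For $e=uv$, take the branch of $\T$ on the side of $u$, truncated at distance $R$ from $u$. Its vertices at distance $R$ are inputs, each labelled by its edge towards $u$. Let $\mathcal I$ be the set of these inputs. Join the roots of two copies of this branch to a new vertex $z$, using the potential $\phi_{uv}$ on both edges. Give $z$ any vertex potential of the system, and call the resulting gadget $\mathsf T_e$.

Fix $\pi\in\Opt$, and take $e$ from Step 1. Choose two realizations of the random BP fixed point on $\T$, with beliefs in the supports of $\pi$, whose messages $h_{uv}$ are at distance at least $c_0$. A vector $s\in\{0,1\}^{\mathcal I}$ selects one of the two beliefs at each input. Let $h(s)$ be the resulting unnormalized message into $z$. Then
\[
d_{\rm H}(h(\mathbf 0),h(\mathbf 1))\ge c_0,\qquad\Theta(s,t)=\log\sum_ce^{\phi_z(c)}h(s)(c)\,h(t)(c),
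\]
where $\Theta$ refers to $\mathsf T_e$. We claim that $\Theta(s,t)$ has a non-zero mixed difference in three distinct coordinates.

Suppose not. Then it is a polynomial of degree at most two, so $\Theta(s,t)=P(s)+P(t)+s^{\mathsf T}Qt$ with $Q$ symmetric. The functions $t\mapsto e^{s^{\mathsf T}Qt}$ span a space of dimension at most $q$, because $h(s)\in\mathbb R^q$.

For $\mathcal J\subseteq\mathcal I$, let $\mathcal V(\mathcal J)$ be the span of those functions with $s$ supported in $\mathcal J$. Start from $\mathcal J=\emptyset$, and add indices one at a time as long as some index increases the dimension. At the end $|\mathcal J|<q$, and $\mathcal V(\mathcal J)$ is closed under multiplication by $e^{(Qt)_i}$ for every $i\notin\mathcal J$. It contains $1$, so it contains the algebra generated by these functions. The dimension of this algebra is the number of values of the map $t\mapsto((Qt)_i)_{i\notin\mathcal J}$.

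A linear map with $m$ non-zero columns takes at least $m+1$ values on the cube. Hence fewer than $q$ indices outside $\mathcal J$ have $Q_{ii}\ne0$, and fewer than $2q$ indices in total.

If $s$ and $t$ differ only at $i$, then $\Theta(s,s)+\Theta(t,t)-2\Theta(s,t)=Q_{ii}$. When $Q_{ii}=0$, equality in the Cauchy--Schwarz inequality gives $h(s)\propto h(t)$. For any $i$, contraction along the path to $z$ gives $d_{\rm H}(h(s),h(t))\le2B\tanh(B/2)^R$. Therefore $d_{\rm H}(h(\mathbf 0),h(\mathbf 1))\le4qB\tanh(B/2)^R<c_0$. This contradiction proves the claim.

The non-zero third difference is evaluated at points in the supports of $\pi$. Replace each evaluation point by a continuous probability density, with respect to $\pi_{e_j}$, that is concentrated near it. We obtain continuous functions $f_j$ with $\E[\Theta\prod_jf_j]\ne0$, three of which have mean zero. After a change of sign, the expectation is positive.

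\medskip\noindent{\em Step 3: groups.}
The function $\Theta$ is additive over the components of a gadget. If we add components and set $f_j\equiv1$ on their inputs, the centered factors cancel the new terms. So the disjoint union $\mathsf T$ of all the $\mathsf T_e$ has the property of Step 2 for every $\pi\in\Opt$.

By continuity, each $\pi\in\Opt$ has a neighborhood on which the property persists in the following sense. If each input draws its belief from any member of the neighborhood, and the three special functions are recentered, then the expectation stays positive. Cover $\Opt$ by $r_0$ such neighborhoods, and let $r=2r_0+1$.

Our gadget is the disjoint union of copies of $\mathsf T$, one for each assignment of groups in $[r]$ to its inputs. Among any $\pi^1,\dots,\pi^r\in\Opt$, three lie in a common neighborhood. Use a copy of $\mathsf T$ that puts the three special inputs in these three groups, and all its other inputs in the first of them. Finally, rescale the $f_j$. \qed

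\section{Proof of Lemma \ref{lem:sparse}}\label{app:sparse}

Constants here depend only on the system, $G$ and the gadget. Put $m=nL$. Let $W_t(x)$ be the factor of the $t$-th tuple; it is bounded above and below by positive constants. Define, summing over configurations on the random cover,
\[
Z^\circ=\sum_xw(x)\prod_tW_t(x).
\]

\medskip\noindent{\em Collisions and short cycles.}
Each drawn edge equals a given edge with probability at most $r/m$. The expected number of discarded tuples is therefore $O(\eta^2m)+o(m)$. By bounded differences, the same bound holds with high probability.

Consider the cover with all the gadgets attached. A given vertex meets $O(1)$ gadgets in expectation. Along any walk of length less than $g$, each newly exposed matching edge or gadget input leads to a vertex that is uniform among at least $n-g$ choices. So the expected number of cycles of length less than $g$ through a given vertex is $O_g(1/n)$. With high probability, only $o(m)$ edges are deleted. Hence
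\[
|\Phi(\widehat G)-\log Z^\circ|\le C\eta^2m+o(m).
\]
For small $\eta$ this is at most $\epsilon\eta m/2$. It remains to prove the lemma for $\log Z^\circ$, with $\epsilon/2$ in place of $\epsilon$.

\medskip\noindent{\em Upper bound.}
Condition on the tuples of edges of $G'$. There are at most $L^k$ possible tuples, and $\eta m\gg L^k$. So with high probability their empirical distribution is within $o(1)$ of $\lambda$ in total variation. For fixed $x$, averaging $W_t(x)$ over the lifts gives $e^\Theta$, evaluated at $\hat b(x)$. By \eqref{eq:count},
\[
\E Z^\circ\le\exp\big(m\max_b\Psi(b)+o(m)\big).
\]
Markov's inequality gives the upper bound.

\medskip\noindent{\em Lower bound: the cover.}
Fix $b$ with $F(b)\ge L(\PS-\delta)$. Define
\[
w'(x)=w(x)e^{-n\|\hat b(x)-b\|}\le w(x),\qquad Z'=\sum_xw'(x).
\]
Rounding $b$ and using \eqref{eq:count}, we get $\E Z'\ge e^{m(\PS-\delta-o(1))}$. Applying \eqref{eq:count} to two replicas and using Lemma \ref{lem:two}, we get $\E Z'^2\le e^{m(2\PS+o(1))}$. By the Paley--Zygmund inequality, $Z'\ge\frac12\E Z'$ with probability at least $e^{-m(2\delta+o(1))}$.

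A transposition in one matching changes $\log Z'$ by $O(1)$. By Azuma's inequality, $\log Z'$ deviates from its mean by $tm$ with probability at most $2e^{-t^2m/C}$. Combining these two facts, with high probability,
\begin{equation}\label{eq:Zp}
\log Z'\ge m(\PS-C\sqrt\delta).
\end{equation}

Let $\tau>0$. Call a pair $(x,y)$ \emph{atypical} if its empirical two-replica pseudomarginal $\hat\beta$ satisfies $\|\hat\beta-b\otimes b\|\ge3\tau L$. For such a pair, either \eqref{eq:stab} applies, or one of $\hat b(x),\hat b(y)$ is at distance at least $\tau L$ from $b$. We may assume $\zeta\le\tau$. By \eqref{eq:count} and Markov's inequality, with high probability,
\begin{equation}\label{eq:atyp}
\sum_{(x,y)\text{ atypical}}w'(x)w'(y)\le e^{m(2\PS-\zeta/2)}.
\end{equation}
Fix a cover that satisfies \eqref{eq:Zp} and \eqref{eq:atyp}.

\medskip\noindent{\em Lower bound: the gadgets.}
Add the factors $W_t$ to $w'$ one at a time. Let $\langle\cdot\rangle$ denote the Gibbs average before step $t$. The earlier factors change each weight by a factor $e^{O(\eta m)}$. So two independent samples are atypical with probability at most $e^{m(-\zeta/2+C\sqrt\delta+C\eta)}$. This is $o(1)$ when $\eta$ and $\delta$ are small in terms of $\zeta$.

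Let $(\tilde e_j)$ be the $t$-th tuple in $G'$, and put $\bar W=e^{\Theta(b_{\tilde e_1},\dots,b_{\tilde e_k})}$. For fixed $x$ and $y$, the average of $(W_t(x)-\bar W)(W_t(y)-\bar W)$ over the lifts is the integral of a bounded function against $\bigotimes_j\hat\beta_{\tilde e_j}$. The integral of the same function against $\bigotimes_j(b_{\tilde e_j}\otimes b_{\tilde e_j})$ is zero. Each $\tilde e_j$ takes each value with probability at most $r/L$. Averaging over the tuple and its lifts therefore gives
\[
\E\big(\langle W_t\rangle-\bar W\big)^2\le\frac CL\big\langle\|\hat\beta-b\otimes b\|\big\rangle\le C\tau+o(1).
\]
So each step increases the expected log-partition function by at least $\E_\lambda\Theta(b)-C\sqrt\tau-o(1)$. Sum over $t$, and apply bounded differences to the independent tuples. With high probability,
\[
\frac{\log Z^\circ}m\ge\PS-C\sqrt\delta+\eta\,\E_\lambda\Theta(b)-C\eta\sqrt\tau-o(1)\ge\Psi(b)-C\sqrt\delta-C\eta\sqrt\tau-o(1).
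\]
Choose $\tau$ with $C\sqrt\tau\le\epsilon/8$. Then let $\eta$ be small in terms of $\zeta(G,\tau)$ and $\epsilon$. Finally, choose $\delta$ small in terms of $\zeta$, with $C\sqrt\delta\le\epsilon\eta/8$. None of these choices depends on $g$, $G'$ or $\lambda$. \qed

\end{document}
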